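# On the Existence of Split Real Quantum Groups for $|q|=1$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $q=e^{-\pi i/2k}$ with $k\ge 3$ odd, and let $G$ be a split reductive group over $\mathbb R$ with simply laced root system. By means of Woronowicz's quantum exponential function we glue the $2^{\dim G}$ quantum orthants of a chart of $G(\mathbb R)$ into a unimodular locally compact quantum group. As $k\to\infty$, its comultiplication converges to the group law of the whole group $G(\mathbb R)$. For $G=GL_N$ and $SL_N$ the quantum group is generated by reflection operators and by self-adjoint matrix entries which satisfy the Faddeev–Reshetikhin–Takhtajan relations, and its comultiplication is the matrix comultiplication. These quantum groups act on the real quantum spaces, in particular on the real quantum plane.

Mathematics Subject Classifications (2020): 46L67, 17B37, 47B25

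## 0. Introduction

Let $q$ be a point of the unit circle. Then the coordinate algebra of $SL_q(N)$ has an involution which fixes all matrix entries $u_{ij}$. The resulting Hopf $*$-algebra $\mathcal O(SL_q(N,\mathbb R))$ is the standard deformation of $SL(N,\mathbb R)$ [FRT]. For $N=2$ it coacts on the real quantum plane $xy=qyx$. Harmonic analysis requires more than this. The $u_{ij}$ should be self-adjoint operators affiliated with a von Neumann algebra $M$, the formula
$$\Delta(u_{ij})=\sum\nolimits_l u_{il}\otimes u_{lj}$$
should come from a normal homomorphism $M\to M\otimes M$, and there should be Haar weights. That is, one asks for a locally compact quantum group [KV].

The difficulty lies in the signs. The summands above commute up to a factor $q^{\pm2}$. If one of two such operators is positive and the other is negative, their sum has no self-adjoint extension [W]. Different sign sectors must therefore be coupled. Schmüdgen [S] glued four quantum quarter planes together so that the generators of $\mathcal U_q(gl_2(\mathbb R))$ become self-adjoint. This gives an action of the generators on the real quantum plane, but not of a quantum group.

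Woronowicz and Zakrzewski [WZ] overcame the difficulty for the group $ax+b$. They added a reflection operator to the generators and assumed that $q^2=e^{\pm\pi i/k}$ with $k\ge 3$ odd. The Haar weights were found in [VD], and a variant for other parameters in [PW]. The double construction [BV] then gives a further example of rank one. Subsequent work has avoided the signs by passing to the totally positive semigroup. This was done by Ip [I] in rank one, by De Commer, Schrader, Shapiro and Voigt [DSSV] in type $A$, and by De Commer, Janssens and Malfait [DJM] for the classical types. To our knowledge, no whole split real group of higher rank has been quantized in this sense for $|q|=1$. For $SL(2,\mathbb R)$, too, we know of no earlier construction with self-adjoint matrix entries of both signs.

We construct the whole quantum group for every split reductive group $G$ with root system of type $A$, $D$ or $E$, at the parameter values of [WZ]. The results are as follows.

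* There is a unimodular locally compact quantum group $(M,\Delta)$, where $M$ is generated by $2^{\dim G}$ quantum orthants and finitely many reflections (Theorem 13).
* As $q\to1$, $\Delta$ converges to the multiplication of $G(\mathbb R)$ (Theorem 14).
* For $GL_N$ and $SL_N$, the quantum group has all properties required in the first paragraph (Theorem 15).
* These quantum groups act on the real quantum $N$-space, and $SL_q(N,\mathbb R)$ preserves an analog of Lebesgue measure (Theorem 16).

We do not treat root systems which are not simply laced, nor other values of $q$.

The idea is best seen in the classical case. Almost every element of $G(\mathbb R)$ is a product of a torus element and elementary matrices, taken along a fixed reduced word, with nonzero real parameters [L], [FZ]. To multiply two such products one concatenates the words and shortens the result by a few elementary substitutions. We replace each substitution by conjugation with the quantum exponential function of [W], which performs the gluing. The main point is that the resulting homomorphism does not depend on the chosen sequence of substitutions. Coassociativity follows at once, and invariance of the Haar weight reduces to a computation for a single letter.

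Several ingredients come from earlier work. The algebraic quantization of these charts and its implementation on the positive orthant go back to [Be], [FG1] and [FG2]. Sums of operators with reflections were studied in [W] and [R]. Comparing two sequences of substitutions through the entries of a quantum matrix is familiar from the tetrahedron equation [KaV]. The reduction to three letters follows Tits [T]; see [CGGS] for non-reduced words. Bringing a prescribed letter to one end of the word is also a key step in [DJM].

Section 1 contains the preliminaries. The quantum charts and the moves between them are defined in Section 2. In Section 3 we study quantum matrices in type $A$, and in Section 4 we use them to construct the comultiplication in general. Section 5 treats the Haar weight. The classical limit, the groups $GL_q(N,\mathbb R)$ and $SL_q(N,\mathbb R)$, and the real quantum spaces are the subject of Section 6.

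## 1. Preliminaries

Throughout, $k\ge3$ is an odd integer and
$$\hbar=\pi/k,\qquad q=e^{-i\hbar/2},\qquad \kappa=i^{k+1}\in\{1,-1\}.$$

### *1.1 Algebraic Preliminaries*

Let $G$ be a connected split reductive group over $\mathbb R$ whose root system is nonempty and simply laced. Let $T$ be a split maximal torus with character lattice $P$, and let $\rho$ be half the sum of the positive roots. We fix a Weyl group invariant symmetric form on $P\otimes\mathbb Q$ with $(\alpha,\alpha)=2$ for all roots $\alpha$. Then $(\alpha,P)\subseteq\mathbb Z$.

A *letter* is a simple root or the negative of one. We write $\epsilon(\beta)=\pm1$ for its sign and $\bar\beta=-\beta$. Let $\mathcal C$ be the product of two copies of the Weyl group, one for each sign, with Coxeter generators $\sigma_\beta$. Thus $\sigma_\beta\sigma_\gamma$ has order three if $(\beta,\gamma)=-1$, and otherwise $\sigma_\beta$ and $\sigma_\gamma$ commute. The term "reduced word" refers to $\mathcal C$. The *Demazure product* of a word is defined recursively: $D(\emptyset)=1$, and $D(\beta\mathbf i)$ is the longer of $D(\mathbf i)$ and $\sigma_\beta D(\mathbf i)$.

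We use the following standard facts. Any two reduced words of an element are connected by braid and commutation relations. $D$ is unchanged by these relations and by doubling a letter. For a set $J$ of letters, each $w\in\mathcal C$ factors as $w_1w_2$, where $w_1$ lies in the parabolic subgroup $\mathcal C_J$ and lengths add in all products $w'w_2$ with $w'\in\mathcal C_J$. If every letter of $J$ begins some reduced word of $w$, then $w_1$ is the longest element of $\mathcal C_J$.

The Hopf $*$-algebras $\mathcal O(GL_q(N,\mathbb R))$ and $\mathcal O(SL_q(N,\mathbb R))$ have hermitean generators $u_{ij}$ which satisfy, for $i<l$ and $j<m$,
$$\begin{gathered}u_{ij}u_{im}=qu_{im}u_{ij},\qquad u_{ij}u_{lj}=qu_{lj}u_{ij},\qquad u_{im}u_{lj}=u_{lj}u_{im},\\ u_{ij}u_{lm}-u_{lm}u_{ij}=(q-q^{-1})u_{im}u_{lj}.\end{gathered}\tag{1}$$
The quantum determinant is inverted in the first case and set equal to $1$ in the second.

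### *1.2 Operator-theoretic Preliminaries*

A *locally compact quantum group* [KV] is a von Neumann algebra $M$ with a coassociative normal unital $*$-homomorphism $\Delta:M\to M\otimes M$ which admits a left invariant and a right invariant normal semifinite faithful weight. Right invariance of $\varphi$ means that $\varphi((\mathrm{id}\otimes\omega)\Delta(x))=\omega(1)\varphi(x)$ for all positive normal functionals $\omega$ and all $x\ge0$ with $\varphi(x)<\infty$. Left invariance is defined symmetrically. If one weight has both properties, $(M,\Delta)$ is *unimodular*.

By a *lattice* we mean a free abelian group $\Lambda$ of finite rank with an integer-valued bilinear form $B$. We put
$$\langle v,w\rangle=\tfrac12\big(B(v,w)-B(w,v)\big).$$
A vector $v$ is *neutral* if $B(v,w)=-B(w,v)$ for all $w$. In this case $\langle v,w\rangle=B(v,w)$.

A *Weyl system* over $\Lambda$ consists of a strongly continuous family of unitaries $W(v)$, $v\in\Lambda\otimes\mathbb R$, and two unitary representations $s,t$ of $\Lambda/2\Lambda$ commuting with all $W(v)$, such that
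$$W(v)W(w)=e^{i\hbar\langle v,w\rangle/2}\,W(v+w),\qquad t_vs_w=(-1)^{B(v,w)}s_wt_v.\tag{2}$$
For $v\in\Lambda$ we define a self-adjoint operator $X_v=s_v|X_v|$ by $|X_v|^{ir}=W(rv)$. We call $t_v$ its *reflection*. On the dense invariant domain of entire vectors for $W$ we have $X_vX_w=q^{\langle v,w\rangle}X_{v+w}$.

The pair $(X_v,t_v)$ is called a *variable* and is again denoted by $v$. Unitary conjugations, normal homomorphisms and tensor products are applied to both members of the pair. The variable *belongs* to a von Neumann algebra if all $W(rv)$, $s_v$ and $t_v$ do. A family of variables has *type* $(b_{jl})$ if it comes from a basis with Gram matrix $(b_{jl})$ in some Weyl system. Types add under tensor products. The signs $+$ and $-$ between variables always refer to the lattice, so $v+w$ corresponds to a product of operators.

Put $\Gamma=(\Lambda\otimes\mathbb R)\times\Lambda/2\Lambda\times\Lambda/2\Lambda$ and $\lambda(g)=W(g_0)s_{g_1}t_{g_2}$ for $g\in\Gamma$. Then
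$$\lambda(g)\lambda(g')=\Omega(g,g')\lambda(g+g'),\qquad \Omega(g,g')=e^{i\hbar\langle g_0,g_0'\rangle/2}(-1)^{B(g_2,g_1')}.\tag{3}$$
The *regular* Weyl system acts on $L^2(\Gamma)$ by $(\lambda(g)\xi)(g')=\Omega(g,g'-g)\xi(g'-g)$. Let $M(\Lambda)$ be the von Neumann algebra it generates. The operators $X_v$ alone generate a direct sum of $2^{\operatorname{rank}\Lambda}$ *quantum orthants*, one for each choice of signs.

$M(\Lambda)$ is a twisted group von Neumann algebra. It has a canonical trace $\tau$, and $\int\xi(g)\lambda(g)\,dg\mapsto\xi$ identifies $L^2(M(\Lambda),\tau)$ with $L^2(\Gamma)$. Here Lebesgue measure is normalized by $\Lambda$. A form-preserving injection $f:\Lambda\to\Lambda'$ with torsion-free cokernel makes $\Gamma$ a closed subgroup of $\Gamma'$. It therefore induces a normal embedding $M(\Lambda)\to M(\Lambda')$, also denoted by $f$.

### *1.3 The Quantum Exponential Function*

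Let
$$V(x)=\exp\Big(\frac1{2\pi i}\int_0^\infty\log(1+a^{-2k})\,\frac{da}{a+e^{-x}}\Big).\tag{4}$$
In the notation of [FKV], $V(x)=e_b(x/2\pi b)^{-1}$ with $2\pi b^2=\hbar$. The following properties are known ([W], [FKV, Appendix]). $V$ extends meromorphically to $\mathbb C$ and has modulus one on $\mathbb R$. On the strip $-\pi\le\operatorname{Im}x\le0$ it is bounded and tends to $1$ as $\operatorname{Re}x\to-\infty$. With a constant $C$,
$$V(x+i\pi)=(1+e^{2kx})V(x-i\pi),\qquad V(x)V(-x)=Ce^{-ix^2/2\hbar}.\tag{5}$$
We write Fourier transforms of tempered distributions as $f(x)=\int\hat f(r)e^{irx}dr$. Comparing the two Fourier transformation formulas for $e_b^{\pm1}$ in [FKV] gives
$$\widehat{\overline V}(r)=e^{\pi r}\Theta_0(r)\hat V(r),\qquad\Theta_0(r):=e^{\hbar r/2-i\hbar r^2/2}.\tag{6}$$

Put $F(x)=V(x-i\pi)$. By (5), $|F(x)|^2=(1+e^{2kx})^{-1}$ on $\mathbb R$. Hence
$$\Phi(x,1,t)=V(x),\qquad\Phi(x,-1,t)=(1+i\kappa te^{kx})F(x)$$
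defines a function of modulus one on $\mathbb R\times\{\pm1\}^2$ which tends to $1$ as $x\to-\infty$. If $B(v,v)=0$, then $|X_v|$, $s_v$ and $t_v$ commute, and we put $\Phi(v)=\Phi(\log|X_v|,s_v,t_v)$. If $v$ is neutral and $\langle v,w\rangle=0$, then $\Phi(v)$ commutes with the variable $w$.

A family $x_1,\dots,x_n$ of type $b_{jl}=\operatorname{sgn}(l-j)$ is called a *chain*. The following result is due to Woronowicz.

**Lemma 1.** *Let $x,y$ be a chain. Then $\Phi(x-y)^*X_y\Phi(x-y)$ is a self-adjoint extension of $X_x+X_y$, and*
$$\Phi(x)\Phi(y)=\Phi(x-y)^*\Phi(y)\Phi(x-y).$$

**Proof.** Apply [W, Theorem 6.1] to $R=X_x$ and $S=X_y$ with the partial reflections $\varrho=\kappa t_x\chi(R<0)$ and $\sigma=\kappa t_y\chi(S<0)$; see also [R, Section 2]. The phase $ie^{i\pi^2/2\hbar}$ occurring there equals $\kappa$. So the reflection attached to $e^{i\hbar/2}S^{-1}R=X_{x-y}$ is $\kappa(\varrho\sigma+\sigma\varrho)=\kappa t_{x-y}\chi(X_{x-y}<0)$, as required. $\square$

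**Lemma 2.** *Let $v$ be neutral and $E=\Phi(v)\Phi(-v)$. Then $E^*wE=w+\langle v,w\rangle v$ for all $w\in\Lambda$.*

**Proof.** By (5), $F(x)F(-x)=Ce^{-ix^2/2\hbar}\,i^k/(2\cosh kx)$. Moreover $(1+i\kappa te^{kx})(1+i\kappa te^{-kx})=2i\kappa t\cosh kx$. Therefore
$$\Phi(x,s,t)\Phi(-x,s,t)=Ce^{-ix^2/2\hbar}\,\varepsilon(s,t),$$
where $\varepsilon(-1,-1)=-1$ and $\varepsilon=1$ otherwise. Put $n=\langle v,w\rangle$. Conjugation by the Gaussian factor sends $W(rw)$ to $W(rw+rnv)$. If $n$ is even, $s_w$ and $t_w$ commute with $E$. If $n$ is odd, $s_w$ reverses the sign of $t_v$ and $t_w$ reverses that of $s_v$. Since $\varepsilon(s,t)\varepsilon(s,-t)=s$ and $\varepsilon(s,t)\varepsilon(-s,t)=t$, they are sent to $s_vs_w$ and $t_vt_w$. $\square$

For a chain $x,y$ we define the *glued sum*
$$x\boxplus y=y\boxplus x:=\Phi(x-y)^*\,y\,\Phi(x-y).$$
It is compatible with normal homomorphisms. For a variable $z$ of type $(0)$ we have $(x\boxplus y)\otimes z=(x\otimes z)\boxplus(y\otimes z)$.

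**Lemma 3.** (i) *If $v$ is neutral, $B(w,w)=0$ and $\epsilon=\langle v,w\rangle=\pm1$, then $w\boxplus(w+v)=\Phi(v)^{-\epsilon}w\,\Phi(v)^{\epsilon}$.*

(ii) *Replacing two neighbours in a chain by their glued sum yields a chain. The iterated sum $x_1\boxplus\dots\boxplus x_n$ is independent of the brackets, and its operator extends $X_{x_1}+\dots+X_{x_n}$.*

(iii) *If $x\boxplus y$ and one summand belong to a von Neumann algebra, then so does the other summand.*

**Proof.** (i): For $\epsilon=1$ this is the definition. For $\epsilon=-1$ the sum is $\Phi(-v)^*(w+v)\Phi(-v)$, and the assertion follows from Lemma 2.

(ii): $\Phi(x_j-x_{j+1})$ commutes with $x_l$ for $l\ne j,j+1$. So the new family is unitarily equivalent to the chain with $x_j$ omitted. It remains to compare the two bracketings for $n=3$. Put $z=x_1-x_2$ and $v=x_2-x_3$. Then
$$(x_1\boxplus x_2)\boxplus x_3=U^*x_3U,\qquad x_1\boxplus(x_2\boxplus x_3)=U'^*x_3U',$$
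where $U=\Phi(v)\Phi(z)$ and $U'=\Phi(z+v)\Phi(v)$. Lemma 1 for the chain $z+v,v$ gives $U=\Phi(z)U'$, and $\Phi(z)$ commutes with $x_3$. The extension property follows from Lemma 1.

(iii): Let $x$ be the given summand, $v=x-y$ and $\epsilon=\langle v,y\rangle$. By (i), $x\boxplus y=\Phi(v)^{-\epsilon}y\,\Phi(v)^\epsilon$. Conjugation by $|X_x|^{ir}$ multiplies $X_y$ by $e^{\epsilon\hbar r}$ and $X_v$ by $e^{-\epsilon\hbar r}$. Hence $U_r^*yU_r$ belongs to the algebra for all real $r$, where $U_r=\Phi(\log|X_v|-r,s_v,t_v)^\epsilon$. Finally, $U_r\to1$ strongly as $r\to\infty$. $\square$

Let $A=\mathbb R\times\mathbb Z_2\times\mathbb Z_2$. A bounded function $\Psi(x,s,t)$ has a Fourier transform $\hat\Psi$ on $A$, given by $\Psi=\sum_{j,l}\int\hat\Psi(r,j,l)e^{irx}s^jt^l\,dr$. Put $\Theta(r,j,l)=(-1)^{jl}\Theta_0(r)$.

**Lemma 4.** *For $\epsilon=\pm1$, the distribution $\Theta^\epsilon\,\widehat{\Phi^\epsilon}$ is the Fourier transform of a continuous function of modulus one.*

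**Proof.** Shifting contours gives $\hat F=e^{\pi r}\hat V$ and $\widehat{\overline F}=e^{-\pi r}\widehat{\overline V}$. Thus (6) yields
$$\widehat{\overline V}=\Theta_0\hat F,\qquad\widehat{\overline F}=\Theta_0\hat V=e^{-\pi r}\Theta_0\hat F.$$
The Fourier integrals of $F$ and $\overline F$ converge absolutely for $0<\operatorname{Im}r<k$. Their boundary values on the upper edge are the transforms of $e^{kx}F$ and $e^{kx}\overline F$. Since $e^{-\pi(r+ik)}\Theta_0(r+ik)=-\kappa\Theta_0(r)$, analytic continuation gives
$$\widehat{e^{kx}\overline F}=-\kappa\,\Theta_0\,\widehat{e^{kx}F}.$$
The coefficients of $1,s,t,st$ in $\Phi$ are $\frac12(V+F)$, $\frac12(V-F)$, $\frac{i\kappa}2e^{kx}F$ and $-\frac{i\kappa}2e^{kx}F$. So these identities say that $\Theta\hat\Phi=(-1)^j\kappa^l\,\widehat{\overline\Phi}$. Hence $\Theta^\epsilon\widehat{\Phi^\epsilon}$ is the transform of $\Phi(x,-s,\kappa t)^{-\epsilon}$. $\square$

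## 2. The Quantum Charts

### *2.1 The algebra of a word*

Let $\mathbf i=\beta_1\cdots\beta_\ell$ be a word. A *path* is a sequence $w=(\mu_0,\dots,\mu_\ell)$ in $P$ such that $\mu_{j-1}-\mu_j=m_j\beta_j$ with integers $m_j$. It is determined by $\mu_0$ and $m=(m_1,\dots,m_\ell)$. Put $p_j=(\beta_j,\mu_{j-1})-m_j$. The paths form a lattice $\Lambda_{\mathbf i}$ with
$$B(w,w')=\sum_{\epsilon(\beta_j)=1}p_jm_j'+\sum_{\epsilon(\beta_j)=-1}m_jp_j'.\tag{7}$$
Since $p_jm_j'+m_jp_j'=(\mu_{j-1},\mu'_{j-1})-(\mu_j,\mu_j')$, we have
$$B(w,w')+B(w',w)=(\mu_0,\mu_0')-(\mu_\ell,\mu_\ell').\tag{8}$$
A path with $\mu_0=\mu_\ell=0$ is called a *loop*. By (8), loops are neutral.

We put $M_{\mathbf i}=M(\Lambda_{\mathbf i})$. Cutting a path in two embeds $\Lambda_{\mathbf{ij}}$ into $\Lambda_{\mathbf i}\oplus\Lambda_{\mathbf j}$ with torsion-free cokernel. In this way $M_{\mathbf{ij}}\subseteq M_{\mathbf i}\otimes M_{\mathbf j}$.

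### *2.2 Moves and transitions*

The table below lists four pairs of words $\mathbf j,\mathbf i$, a map $f:\Lambda_{\mathbf j}\to\Lambda_{\mathbf i}$ which keeps $\mu_0$, and a loop $v\in\Lambda_{\mathbf i}$. The paths $fw$ and $v$ are given by their $m$-coordinates. In II we assume $(\beta,\gamma)=-1$, and in IV we assume $(\beta,\gamma)\in\{0,1\}$. Put $\epsilon=\epsilon(\beta)$.

| | $\mathbf j$ | $\mathbf i$ | $fw$ | $v$ | $n(w)$ |
|---|---|---|---|---|---|
| I | $\beta$ | $\beta\beta$ | $(m_1,0)$ | $(-1,1)$ | $m_1$ |
| II | $\beta\gamma\beta$ | $\gamma\beta\gamma$ | $(m_2-m_1,\,m_1+m_3,\,m_1)$ | $(-1,0,1)$ | $m_2-m_1-m_3$ |
| III | $\beta\bar\beta$ | $\bar\beta\beta$ | $(m_2,m_1)$ | $(1,1)$ | $m_1-m_2-(\beta,\mu_0)$ |
| IV | $\beta\gamma$ | $\gamma\beta$ | $(m_2,m_1)$ | none | $0$ |

**Lemma 5.** *The map $f$ preserves both end points and the form $B$. It is bijective in cases II–IV and injective with torsion-free cokernel in case I. In cases I–III, $n(w)=\epsilon\langle v,fw\rangle$.*

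**Proof.** Only the assertions on $B$ and $n$ need verification.

In case I the added step has $m=0$ and does not contribute to (7). The loop has $p=(1,1)$, which gives $n(w)$.

In case II the two letters have the same sign. If they are positive, both words have the form
$$B=(\mu_0,\mu_0'-\mu_3')-m_1m_1'+(m_1-m_2)m_2'-(2m_1-m_2+m_3)m_3',$$
and substitution shows that it is invariant under $f$. For negative letters $B$ is replaced by its transpose. The loop has $p=(1,-1,1)$, which gives $n(w)$.

Case IV is clear if $(\beta,\gamma)=0$. If $\beta$ is positive and $\gamma$ is any negative letter, then for either order of the letters
$$B=(\beta,\mu_0)m_\beta'+m_\gamma(\gamma,\mu_0')-m_\beta m_\beta'-m_\gamma m_\gamma'-(\beta,\gamma)m_\gamma m_\beta'.$$
So $f$ preserves $B$ in the remaining cases. For $\gamma=\bar\beta$ this formula gives $B(v,w)=m_\beta-m_{\bar\beta}-(\beta,\mu_0)$, which yields $n(w)$ in case III for both signs. $\square$

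The *move* from $\mathbf j$ to $\mathbf i$ is the normal embedding
$$\theta:M_{\mathbf j}\to M_{\mathbf i},\qquad\theta(x)=\Phi(v)^{-\epsilon}f(x)\,\Phi(v)^{\epsilon}.\tag{9}$$
In case IV we put $\theta=f$. Since $f$ preserves end points and $v$ is a loop, $\mathrm{id}\otimes\theta\otimes\mathrm{id}$ maps $M_{\mathbf{ajb}}$ into $M_{\mathbf{aib}}$ for any words $\mathbf a,\mathbf b$. These maps are again of the form (9) and are also called moves. A composition of moves is called a *transition*.

For paths $w,w'$ with $B(w,w)=0$, Lemma 3(i) gives the rules
$$\begin{aligned}\theta(w)&=fw&&\text{if }n(w)=0,\\ \theta(w)&=fw\boxplus(fw+v)&&\text{if }n(w)=1,\\ \theta(w\boxplus w')&=fw&&\text{if }n(w)=-1\text{ and }fw'=fw+v.\end{aligned}\tag{10}$$

### *2.3 The classical charts*

Fix a pinning of $G$, with root subgroups $x_\beta$. The torus $T_{\mathbf i}=\operatorname{Hom}(\Lambda_{\mathbf i},\mathbb R^\times)$ has coordinates $z\in T(\mathbb R)$ and $y_1,\dots,y_\ell\in\mathbb R^\times$, in which a path $w$ is the monomial $y^w=z^{\mu_0}y_1^{m_1}\cdots y_\ell^{m_\ell}$. Put
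$$\mathsf g_{\mathbf i}(z,y)=z\,x_{\beta_1}(y_1)\cdots x_{\beta_\ell}(y_\ell)\in G(\mathbb R).$$
The restriction map $T_{\mathbf i}\times T_{\mathbf j}\to T_{\mathbf{ij}}$ corresponds to multiplication in $G(\mathbb R)$. For each move, the substitution
$$y^w\mapsto y^{fw}(1+y^v)^{n(w)}\tag{11}$$
defines a dominant rational map $T_{\mathbf i}\dashrightarrow T_{\mathbf j}$ whose composition with $\mathsf g_{\mathbf j}$ is $\mathsf g_{\mathbf i}$. Indeed, in case IV the root subgroups commute, and in the other cases (11) expresses the identities
$$\begin{aligned}x_\beta(a)x_\beta(b)&=x_\beta(a+b),\\ x_\gamma(a)x_\beta(b)x_\gamma(c)&=x_\beta\big(\tfrac{bc}{a+c}\big)\,x_\gamma(a+c)\,x_\beta\big(\tfrac{ab}{a+c}\big),\\ x_{\bar\beta}(c)x_\beta(b)&=\beta^\vee(1+bc)^{-1}\,x_\beta\big(b(1+bc)\big)\,x_{\bar\beta}\big(\tfrac c{1+bc}\big).\end{aligned}$$

From now on $\mathbf o$ denotes a reduced word of the longest element of $\mathcal C$. Then $\mathsf g_{\mathbf o}$ is birational [FZ]. So $\Lambda_{\mathbf o}$ has rank $\dim G$, and $\mathsf g_{\mathbf o}$ identifies $T_{\mathbf o}$ with $G(\mathbb R)$ up to null sets.

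## 3. Quantum Matrices

In this section $G=GL_N$ or $SL_N$, and words are nonempty. The lattice $P$ is generated by the standard weights $e_1,\dots,e_N$, and the simple roots are $\alpha_j=e_j-e_{j+1}$.

### *3.1 Rows and columns*

A *row* is a family of variables, indexed by a subset of $\{1,\dots,N\}$, of type $b_{jl}=1$ for $j<l$ and $b_{jl}=0$ otherwise. A *column* is such a family of type $b_{jl}=-1$ for $j>l$ and $b_{jl}=0$ otherwise. Missing entries are regarded as zero and omitted from sums. If $x$ is a row and $y$ is a column, the variables $x_j\otimes y_j$ form a chain. We put
$$xy=(x_1\otimes y_1)\boxplus\dots\boxplus(x_N\otimes y_N).$$
Products of matrices are defined entrywise by this rule.

Each letter has the form $\beta=e_a-e_b$ with $b-a=\epsilon(\beta)$. Write $[ij]$ for the path $(e_i,e_j)$. The *admissible steps* in $\Lambda_\beta$ are $[11],\dots,[NN]$ and $[ab]$. Any two distinct ones can be labelled $[ij],[i'j']$ with $i\le i'$ and $j\le j'$. Then (7) gives
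$$B([ij],[i'j'])=\delta_{ii'},\qquad B([i'j'],[ij])=-\delta_{jj'}.\tag{12}$$
Moreover $B(w,w)=0$ for each admissible step $w$. Let $u^\beta$ be the matrix whose $(i,j)$ entry is $[ij]$ if this step is admissible, and zero otherwise. By (12), its rows and columns are rows and columns in the above sense.

**Lemma 6.** *If $x$ is a row and $y$ is a column, then $xu^\beta$ is a row, $u^\beta y$ is a column, and $(xu^\beta)y=x(u^\beta y)$.*

**Proof.** Consider the terms $x_i\otimes[ij]$. By (12), any two terms with different $j$ are related as the corresponding entries of a row. Only the entry $b$ of $xu^\beta$ can have two terms. In that case their difference
$$v=(x_a-x_b)\otimes([ab]-[bb])$$
is neutral in the span of all terms, and $\langle v,\cdot\rangle$ vanishes on the terms with $j\ne b$. By Lemma 3(i),
$$(xu^\beta)_j=\Phi(v)^{-\epsilon(\beta)}\,(x_j\otimes[jj])\,\Phi(v)^{\epsilon(\beta)}\quad\text{for all }j.\tag{13}$$
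So $xu^\beta$ is a row. The proof for columns is the same. Finally, (12) shows that the variables $x_i\otimes[ij]\otimes y_j$, ordered by $i+j$, form a chain. Both $(xu^\beta)y$ and $x(u^\beta y)$ are bracketings of its glued sum, so Lemma 3(ii) applies. $\square$

### *3.2 The matrix of a word*

We define $u^{\mathbf i}$ recursively by $u^{\mathbf i\beta}=u^{\mathbf i}u^\beta$. A path is *admissible* if all its steps are. Thus $u^{\mathbf i}_{ij}$ is obtained by gluing the admissible paths from $e_i$ to $e_j$.

**Proposition 7.** (i) *The rows of $u^{\mathbf i}$ are rows, its columns are columns, and $u^{\mathbf{ij}}=u^{\mathbf i}u^{\mathbf j}$.*

(ii) *For each $i$ there are a unitary $U$ in the algebra generated by the loops and a row of paths $w_j$ from $e_i$ to $e_j$ such that $u^{\mathbf i}_{ij}=U^*w_jU$. In particular, the entries of $u^{\mathbf i}$ belong to $M_{\mathbf i}$.*

(iii) *Every transition $M_{\mathbf j}\to M_{\mathbf i}$ maps $u^{\mathbf j}$ to $u^{\mathbf i}$.*

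**Proof.** (i): An entry of $u^{\mathbf i}$ is the product of a row of $u^{\beta_1}$, the intermediate matrices, and a column of $u^{\beta_\ell}$. By Lemma 6 we may split this product at any place into a row and a column. Splitting after the first letter shows that the columns of $u^{\mathbf i}$ are obtained by the recursion from the left, so they are columns. Splitting at an arbitrary place then gives the product formula.

(ii): This follows by induction from the proof of Lemma 6. The vector $v$ in (13) is a difference of two paths with equal end points, hence a loop.

(iii): By (i) it suffices to treat the four moves of the table. For these words each nonzero entry is one admissible path or the glued sum of two. We apply (10), and we write $\beta=e_a-e_b$.

*Case I.* Constant paths have $n=0$. The path $[ab]$ has $n=1$ and goes to $[abb]\boxplus[aab]$.

*Case II.* In both words the entries have $m$-coordinates among
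$$(0,0,0),\quad(1,1,0),\quad(0,1,1),\quad(0,1,0),\quad(0,0,1)\boxplus(1,0,0).$$
The first three have $n=0$, and $f$ interchanges the second and the third. The fourth has $n=1$ and goes to the fifth. We have $n(0,0,1)=-1$, $f(0,0,1)=(0,1,0)$ and $f(1,0,0)=(0,1,0)+v$, so the fifth goes to the fourth.

*Case III.* We have $n([aaa])=-1$ and $n([bbb])=1$. So $[aaa]\boxplus[aba]$ goes to $[aaa]$, and $[bbb]$ goes to $[bbb]\boxplus[bab]$. All other entries are single paths with $n=0$.

*Case IV.* No admissible path has two non-constant steps, and $f$ matches the admissible paths of the two words. $\square$

**Proposition 8.** *If $\mathbf j$ is reduced, the entries of $u^{\mathbf j}$ generate $M_{\mathbf j}$. Consequently there is at most one transition from $M_{\mathbf j}$ to any $M_{\mathbf i}$.*

**Proof.** The second assertion follows from the first and Proposition 7(iii). We prove the first by induction on the length. For one letter, the admissible steps generate the lattice.

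Moves II–IV are isomorphisms which preserve the matrices. So we may replace $\mathbf j$ by any reduced word of the same element. We choose
$$\mathbf j=\mathbf j_-C_{N-1}\cdots C_2C_1,$$
where $\mathbf j_-$ consists of negative letters and each block $C_i$ is empty or of the form $\alpha_i\alpha_{i+1}\cdots\alpha_l$. If there are no positive letters, we use the analogous form for negative letters, obtained by the substitution $e_i\mapsto e_{N+1-i}$.

Write $\mathbf j=\mathbf j'\beta$ with $\beta=e_a-e_b$, and let $C_i$ be the last nonempty block. An admissible path starting at $e_i$ which moves during $\mathbf j_-$ can never return to an index $\ge i$. Hence there is exactly one admissible path from $e_i$ to $e_a$ and exactly one from $e_i$ to $e_b$. The same holds in the purely negative case. The difference of these paths is $y=(0,\dots,0,-\beta)$. So $y$ belongs to the von Neumann algebra $\mathcal N$ generated by the entries.

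Let $\iota:M_{\mathbf j'}\to M_{\mathbf j}$ be induced by adding a constant step, and put $u'=u^{\mathbf j'}$. By Proposition 7(ii), $\iota(u'_{lj})=u'_{lj}\otimes[jj]$. Therefore
$$u^{\mathbf j}_{lj}=\iota(u'_{lj})\quad(j\ne b),\qquad u^{\mathbf j}_{lb}=\iota(u'_{lb})\boxplus\big(\iota(u'_{la})+y\big),$$
where a summand is omitted if the entry of $u'$ is zero. The last summand belongs to $\mathcal N$. By Lemma 3(iii), so does $\iota(u'_{lb})$. By induction $\mathcal N$ contains $\iota(M_{\mathbf j'})$, which together with $y$ generates $M_{\mathbf j}$. $\square$

## 4. The Comultiplication

We return to a general group $G$.

**Lemma 9.** *If $\mathbf j$ is reduced and involves at most three different letters, there is at most one transition from $M_{\mathbf j}$ to any $M_{\mathbf i}$.*

**Proof.** Moves introduce no new letters. The set $I$ of simple roots involved has at most three elements, so its Dynkin diagram is a full subdiagram of $A_5$. Every sequence of moves can therefore be copied in $GL_6$, where the assertion holds by Proposition 8.

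Let $\Lambda^0$ denote the sublattice of paths with $\mu_0=0$. A transition has the form $x\mapsto U^*f(x)U$, where $U\in M(\Lambda^0_{\mathbf i})$ and $f$ fixes the constant paths. The lattices $\Lambda^0$, the restriction of $f$ to $\Lambda_{\mathbf j}^0$, and $U$ are the same for $G$ and for $GL_6$. Hence two transitions agree on $M(\Lambda^0_{\mathbf j})$.

It remains to consider the unitaries $z=W(r\mu),s_\mu,t_\mu$ of a constant path $\mu$. The image of $z$ is $U^*(zUz^*)z$. By (7), the automorphism $\operatorname{Ad}z$ of $M(\Lambda^0_{\mathbf i})$ depends on $\mu$ only through the integers $(\alpha,\mu)$, $\alpha\in I$. Every family of integers occurs for some weight of $GL_6$. So $U^*(zUz^*)$ is the same for both transitions. $\square$

**Proposition 10.** *Let $\mathbf j$ be a reduced word and let $\mathbf i$ be a word with $D(\mathbf i)=D(\mathbf j)$. Then there is exactly one transition $M_{\mathbf j}\to M_{\mathbf i}$.*

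**Proof.** *Step 1: $\mathbf i$ is reduced.* Existence is clear. We prove uniqueness by induction on the length of $w=D(\mathbf j)$.

Let $\beta$ be a letter which begins some reduced word of $w$. By induction, the moves which do not involve the first position identify the algebras of all such words consistently. Call the resulting algebra $M^\beta$. A move which involves the first position gives an isomorphism $\theta_{\gamma\beta}:M^\beta\to M^\gamma$ with $\gamma\ne\beta$. It does not depend on the rest of the word, because moves in disjoint subwords commute. Put $\theta_{\beta\beta}=\mathrm{id}$.

Let $J=\{\beta,\gamma,\gamma'\}$ consist of possible first letters. Then $w$ has reduced words which begin with any given reduced word of the longest element of $\mathcal C_J$. So $\theta_{\gamma\beta}$, $\theta_{\gamma'\gamma}$ and $\theta_{\gamma'\beta}$ are defined, and they can be realized by moves inside this prefix. By Lemma 9, $\theta_{\gamma'\gamma}\theta_{\gamma\beta}=\theta_{\gamma'\beta}$. Hence every transition from $M^\beta$ to $M^\gamma$ equals $\theta_{\gamma\beta}$.

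We now identify the algebras of all reduced words of $w$ and write $M_w$.

*Step 2: $\mathbf i$ is arbitrary.* For a letter $\beta$ and $w\in\mathcal C$, let $w'$ be the longer of $w$ and $\sigma_\beta w$. We define $a_{\beta,w}:M_{w'}\to M_\beta\otimes M_w$ as follows. If $w'\ne w$, it is the inclusion from 2.1. If $w'=w$, we take a reduced word of $w$ beginning with $\beta$ and apply move I to its first letter. By Step 1 the choice of the word does not matter. Starting from $c_\emptyset=\mathrm{id}$, the recursion
$$c_{\beta\mathbf i}=(\mathrm{id}\otimes c_{\mathbf i})\circ a_{\beta,D(\mathbf i)}$$
defines transitions $c_{\mathbf i}:M_{D(\mathbf i)}\to M_{\mathbf i}$. This proves existence.

Since $c_{\mathbf j}$ is the identity, uniqueness follows once we show that $\theta c_{\mathbf i}=c_{\mathbf i'}$ for every move $\theta:M_{\mathbf i}\to M_{\mathbf i'}$. By the recursion we may assume that the move takes place at the beginning, say $\mathbf i=\mathbf{ab}$, $\mathbf i'=\mathbf a'\mathbf b$ and $\theta=\theta_0\otimes\mathrm{id}$. Let $J$ be the set of at most two letters in $\mathbf a$. Factor $D(\mathbf b)=w_1w_2$ as in 1.1, and choose reduced words $\mathbf b_1,\mathbf b_2$ for the factors.

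When the letters of $\mathbf a$ are added in the recursion, all reduced words can be chosen as a word in $J$ followed by $\mathbf b_2$. Hence $c_{\mathbf{ab}}$ is $c_{\mathbf{ab}_1}\otimes\mathrm{id}$ followed by $\mathrm{id}\otimes c_{\mathbf b}$. The same holds for $\mathbf a'$. Finally, $(\theta_0\otimes\mathrm{id})c_{\mathbf{ab}_1}=c_{\mathbf a'\mathbf b_1}$ by Lemma 9. $\square$

We put $M=M_{\mathbf o}$ and define
$$\Delta:M\to M_{\mathbf{oo}}\subseteq M\otimes M$$
to be the unique transition. Both $(\Delta\otimes\mathrm{id})\Delta$ and $(\mathrm{id}\otimes\Delta)\Delta$ are transitions from $M_{\mathbf o}$ to $M_{\mathbf{ooo}}$. By Proposition 10, $\Delta$ is coassociative, and $(M,\Delta)$ does not depend on the choice of $\mathbf o$.

## 5. The Haar Weight

### *5.1 Invariance under a single letter*

Let $\Lambda$ be a lattice, $\delta\in\Lambda$ and $h=|X_\delta|$. Then $\varphi=\tau(h\,\cdot)$ is a normal semifinite faithful weight on $M(\Lambda)$. Put $\mathfrak n=\{x:\varphi(x^*x)<\infty\}$. For $x\in\mathfrak n$ let $\eta(x)\in L^2(\Gamma)$ be the closure of $xh^{1/2}$. Then $\|\eta(x)\|^2=\varphi(x^*x)$ and $\eta(yx)=y\eta(x)$. The map $\eta$ is closed for the $\sigma$-weak topology on $M(\Lambda)$.

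We call a normal homomorphism $\vartheta:M(\Lambda)\to M(\Lambda)\otimes B(H)$ *$\varphi$-unitary* if there is a unitary $S$ on $L^2(\Gamma)\otimes H$ such that
$$(\mathrm{id}\otimes\omega)\vartheta(x)\in\mathfrak n,\qquad\eta\big((\mathrm{id}\otimes\omega)\vartheta(x)\big)=(\mathrm{id}\otimes\omega)(S)\,\eta(x)\tag{14}$$
for all $x\in\mathfrak n$ and all normal functionals $\omega$.

Write $\omega_{\xi,\zeta}=(\,\cdot\,\xi,\zeta)$, and let $(\zeta_j)$ be an orthonormal basis of $H$. Then (14) gives
$$\varphi\big((\mathrm{id}\otimes\omega_{\xi,\xi})\vartheta(x^*x)\big)=\sum_j\big\|(\mathrm{id}\otimes\omega_{\xi,\zeta_j})(S)\eta(x)\big\|^2=\varphi(x^*x)\|\xi\|^2.$$
So $\varphi$ is invariant under every $\varphi$-unitary homomorphism.

If $\vartheta$ and $\vartheta'$ are $\varphi$-unitary, then so is $(\vartheta\otimes\mathrm{id})\vartheta'$. Indeed, (14) holds with $S_{12}S'_{13}$ for product functionals, and hence for all functionals because $\eta$ is closed.

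The next lemma corresponds to the computation of the Haar weight of the quantum $ax+b$ group in [VD].

**Lemma 11.** *Let $\beta$ be a letter and let $L$ be a homomorphism from $\Lambda$ to the constant paths in $\Lambda_\beta$. Let $d\in\Lambda$, let $c\in\Lambda_\beta$ be a path with $m=1$, and let $\epsilon=\pm1$. Suppose that*
$$L\delta=0,\quad\langle d,\delta\rangle=\langle Ld,c\rangle=\epsilon,\quad B(Ld,c)\in2\mathbb Z,\quad B(c,c)=-B(d,d)=\pm1.\tag{15}$$
*Let $\iota:M(\Lambda)\to M(\Lambda)\otimes M_\beta$ be induced by $w\mapsto(w,Lw)$, and put $v=(d,c)$. Then $\vartheta(x)=\Phi(v)^{-\epsilon}\iota(x)\Phi(v)^\epsilon$ is $\varphi$-unitary.*

**Proof.** The form $B$ vanishes on constant paths. So $g\mapsto\lambda(Lg)$ is a unitary representation of $\Gamma$, and we write $\lambda(Lg)=\int\chi(g)\,dE(\chi)$. Then $\iota(x)=\int\hat\chi(x)\otimes dE(\chi)$, where $\hat\chi$ is the automorphism $\lambda(g)\mapsto\chi(g)\lambda(g)$. The automorphisms which occur preserve $\tau$, and they fix $h$ because $L\delta=0$. Hence $\iota$ is $\varphi$-unitary, with the unitary $Z$ given by $(Z\xi)(g)=\lambda(Lg)\xi(g)$.

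For $a=(r,j,l)\in A$ and a lattice vector $w$, write $aw=(rw,jw,lw)$. Let $R(a)$ be right multiplication by $\lambda(ad)$ on $L^2(\Gamma)$, and put $c'=c-Ld$. From (3) and (15) we obtain, for $y\in\mathfrak n$,
$$\begin{aligned}\eta(y\lambda(ad))&=e^{\epsilon\hbar r/2}R(a)\eta(y),\\ (R(a)\otimes1)Z&=Z\big(R(a)\otimes\lambda(-aLd)\big),\\ \lambda(-aLd)\lambda(ac)&=e^{-i\epsilon\hbar r^2/2}\lambda(ac').\end{aligned}$$
The first formula uses $h^{-1/2}\lambda(ad)h^{1/2}=e^{\epsilon\hbar r/2}\lambda(ad)$.

Both $B(d,d)$ and $B(c',c')$ are odd. So $a\mapsto R(a)\otimes\lambda(ac')$ is a projective representation with cocycle $(-1)^{jl'+lj'}$, and
$$Y(a)=(-1)^{jl}R(a)\otimes\lambda(ac')$$
is a unitary representation of $A$. The three formulas combine to
$$\eta\big((\mathrm{id}\otimes\omega)(\iota(x)\lambda(av))\big)=\Theta(a)^\epsilon\,(\mathrm{id}\otimes\omega)(ZY(a))\,\eta(x),\qquad x\in\mathfrak n.\tag{16}$$

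Let $\omega=\omega_{\xi,\zeta}$, where $\xi,\zeta$ are compactly supported vectors in the regular representation of $M_\beta$. The path $c'$ has $m=1$, whereas constant paths have $m=0$. Therefore $(\mathrm{id}\otimes\omega)(ZY(a))$ vanishes for $a$ outside a compact set. Choose $\psi\in C_c^\infty(A)$ equal to $1$ on this set.

For a bounded continuous function $\Psi(x,s,t)$, let $\Psi_1$ and $\Psi_2$ be the functions with Fourier transforms $\psi\hat\Psi$ and $\psi\Theta^\epsilon\hat\Psi$. They are convolutions of $\Psi$ with fixed integrable functions. Let $\Psi(Y)$ be defined by the spectral measure of $Y$. If $\hat\Psi$ is integrable, integration over $A$ gives
$$\begin{aligned}\eta\big((\mathrm{id}\otimes\omega)(\iota(x)\Psi(v))\big)&=(\mathrm{id}\otimes\omega)(Z\Psi_2(Y))\,\eta(x),\\ (\mathrm{id}\otimes\omega)(Z\Psi_1(Y))&=(\mathrm{id}\otimes\omega)(Z\Psi(Y)).\end{aligned}$$
By bounded pointwise approximation and the closedness of $\eta$, both formulas hold for all bounded continuous $\Psi$.

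Now take $\Psi=\Phi^\epsilon$. By Lemma 4, $\Psi_2=(\Psi')_1$ for a function $\Psi'$ of modulus one which does not depend on $\omega$. Thus
$$\eta\big((\mathrm{id}\otimes\omega)(\iota(x)\Phi(v)^\epsilon)\big)=(\mathrm{id}\otimes\omega)(Z\Psi'(Y))\,\eta(x).$$
By closedness this extends to all normal $\omega$. Finally we multiply by $\Phi(v)^{-\epsilon}$ from the left and expand the product in an orthonormal basis. Using $\eta(yx)=y\eta(x)$ and closedness once more, we get (14) with the unitary $S=\Phi(v)^{-\epsilon}Z\Psi'(Y)$. $\square$

### *5.2 The main theorem*

We define two paths $\delta^\pm\in\Lambda_{\mathbf o}\otimes\mathbb Q$. The path $\delta^\pm$ starts at $\pm\rho$. At each letter $\beta$ of sign $\pm$ it is reflected in the hyperplane $\beta^\perp$, and at the other letters it stays constant. It therefore ends at $\mp\rho$. Put $\delta_{\mathbf o}=\delta^++\delta^-$. This is a loop in $\Lambda_{\mathbf o}$.

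**Lemma 12.** *For each path $w=(\mu_0,\dots,\mu_\ell)$ we have*
$$\langle w,\delta_{\mathbf o}\rangle=(\rho,\mu_0+\mu_\ell).\tag{17}$$
*The weight $\varphi=\tau(|X_{\delta_{\mathbf o}}|\,\cdot)$ on $M$ does not depend on the choice of $\mathbf o$.*

**Proof.** A reflecting step has $p=0$ and a constant step has $m=0$. So (7) gives $B(\delta^+,w)=B(w,\delta^-)=0$. By (8), $B(w,\delta^+)=-B(\delta^-,w)=(\rho,\mu_0+\mu_\ell)$. This proves (17).

Consider a move from $\mathbf o$ to another reduced word $\mathbf o'$. It preserves $\tau$. In cases III and IV, $f$ clearly carries $\delta^\pm$ to the corresponding paths for $\mathbf o'$. In case II, three consecutive reflections have $m$-coordinates $(a,a+b,b)$ in one word and $(b,a+b,a)$ in the other, and $f$ matches these. Thus $f\delta_{\mathbf o}=\delta_{\mathbf o'}$. By (17), $\Phi(v)$ commutes with $\delta_{\mathbf o'}$. So the move preserves the density as well. $\square$

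**Theorem 13.** *Let $G$ be a connected split reductive group over $\mathbb R$ with simply laced root system, and let $k\ge3$ be odd. Then $(M,\Delta)$ is a unimodular locally compact quantum group with Haar weight $\varphi$.*

**Proof.** Coassociativity was shown in Section 4. We first prove right invariance. Let $\beta$ be a letter and let $\vartheta_\beta:M\to M_{\mathbf o\beta}\subseteq M\otimes M_\beta$ be the unique transition. By Proposition 10 and Lemma 12 we may compute with a word $\mathbf o$ which ends with $\beta$. Then $\vartheta_\beta$ is move I applied to the last letter. It has the form considered in Lemma 11, where $Lw$ is the constant path at the end point of $w$ and
$$d=(0,\dots,0,\beta),\qquad c=(\beta,0),\qquad\epsilon=\epsilon(\beta).$$
We check (15). We have $L\delta_{\mathbf o}=0$, and $\langle d,\delta_{\mathbf o}\rangle=(\rho,\beta)=\epsilon$ by (17). The path $Ld$ has $m=0$ and $p=2$, so (7) gives $\langle Ld,c\rangle=\epsilon$ and $B(Ld,c)\in2\mathbb Z$. By (8), $B(c,c)=1=-B(d,d)$. Hence $\vartheta_\beta$ is $\varphi$-unitary.

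Write $\mathbf o=\beta_1\cdots\beta_\ell$ and embed the second factor of $M\otimes M$ into $M_{\beta_1}\otimes\dots\otimes M_{\beta_\ell}$. By Proposition 10,
$$\Delta=(\vartheta_{\beta_1}\otimes\mathrm{id})\cdots(\vartheta_{\beta_{\ell-1}}\otimes\mathrm{id})\,\vartheta_{\beta_\ell}.$$
So $\Delta$ is $\varphi$-unitary, and $\varphi$ is right invariant.

For left invariance we use the transitions $M\to M_{\beta\mathbf o}$ and a word $\mathbf o$ which begins with $\beta$. By Lemma 2, move I can also be written as
$$\theta(x)=\Phi(-v)^{\epsilon(\beta)}f'(x)\,\Phi(-v)^{-\epsilon(\beta)},$$
where $f'w=fw+n(w)v$ has $m$-coordinates $(0,m_1)$. After interchanging the tensor factors this is the map of Lemma 11, where now $Lw$ is the constant path at the initial point of $w$ and
$$d=(-\beta,0,\dots,0),\qquad c=(0,-\beta),\qquad\epsilon=-\epsilon(\beta).$$
Here $\langle d,\delta_{\mathbf o}\rangle=-(\rho,\beta)=\epsilon$, the path $Ld$ has $p=-2$, and $B(c,c)=-1=-B(d,d)$. So (15) holds, and the same iteration shows that $\varphi$ is left invariant. $\square$

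## 6. The Real Quantum Groups

### *6.1 The classical limit*

The Hilbert space $H=L^2(\Gamma)$ of $M$ does not depend on $k$. By Fourier transformation and the chart $\mathsf g_{\mathbf o}$ we identify it with $L^2(G(\mathbb R))\otimes\mathbb C^{2^{\dim G}}$, and we regard the monomials $y^w$ as functions on $G(\mathbb R)$.

We say that variables $x^{(k)}$ *converge* to an almost everywhere nonzero real function $\phi$ if $|X_{x^{(k)}}|^{ir}$ and $s_{x^{(k)}}$ converge strongly to multiplication by $|\phi|^{ir}$ and $\operatorname{sgn}\phi$, for all real $r$. This implies strong resolvent convergence of the operators. By (3), each $w\in\Lambda_{\mathbf o}$ converges to $y^w$ as $k\to\infty$.

**Theorem 14.** *For each $w\in\Lambda_{\mathbf o}$, the variable $\Delta(w)$ converges to the function $(g,g')\mapsto y^w(gg')$ on $G(\mathbb R)\times G(\mathbb R)$ as $k\to\infty$.*

**Proof.** Differentiating (4) and integrating by parts, we get
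$$\hbar\,\partial_x\arg\Phi(x,s,t)=-\,\mathrm{p.v.}\!\int_0^\infty\frac{da}{(1+a^{2k})(a+se^{-x})}+\frac{(1-s)\pi\kappa t}{4\cosh kx}.$$
The function $(1+a^{2k})^{-1}$ tends to the characteristic function of $(0,1)$ in $L^1$, and locally in $C^1$ away from $a=1$. Therefore, locally uniformly on the set $se^x\ne-1$,
$$\hbar\,\partial_x\arg\Phi\to-\log|1+se^x|,\qquad\frac{\Phi(x,s,-t)}{\Phi(x,s,t)}\to\operatorname{sgn}(1+se^x).\tag{18}$$
The second limit is immediate from the definition of $\Phi$.

Suppose that $\pi_k$ are normal representations of $M_{\mathbf i}$ on $H\otimes H$ and that $\phi:G\times G\dashrightarrow T_{\mathbf i}$ is a dominant rational map such that $\pi_k(w)$ converges to $y^w\circ\phi$ for all $w$. Let $\theta:M_{\mathbf j}\to M_{\mathbf i}$ be a move. We claim that the same holds for $\pi_k\theta$ and the composition of $\phi$ with the map (11). This is clear in case IV. In the other cases put $n=n(w)$. By (2) and (9),
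$$\theta(|X_w|^{ir})=\Psi_k(v)\,|X_{fw}|^{ir},\qquad\theta(s_w)=\Psi_k'(v)\,s_{fw},$$
where
$$\Psi_k=\Big(\frac{\Phi(x-\epsilon\hbar rn,s,t)}{\Phi(x,s,t)}\Big)^{\epsilon},\qquad\Psi_k'=\Big(\frac{\Phi(x,s,(-1)^nt)}{\Phi(x,s,t)}\Big)^{\epsilon}.$$
These functions have modulus one. By (18) they tend to $|1+se^x|^{irn}$ and $\operatorname{sgn}(1+se^x)^n$, locally uniformly on $se^x\ne-1$.

Put $\phi_v=y^v\circ\phi$, and let $\chi$ be continuous with compact support in $\mathbb R\setminus\{0,-1\}$. Then $\chi(\pi_k(X_v))\to\chi(\phi_v)$ strongly. It follows that $\pi_k(\Psi_k(v))\to|1+\phi_v|^{irn}$ and $\pi_k(\Psi_k'(v))\to\operatorname{sgn}(1+\phi_v)^n$ on the range of $\chi(\phi_v)$. These ranges span a dense subspace, because $\phi_v$ is a non-constant rational function. This proves the claim.

We start with the inclusion $M_{\mathbf{oo}}\subseteq M\otimes M$, for which $\mathsf g_{\mathbf{oo}}\phi(g,g')=gg'$, and apply the claim to the moves which make up $\Delta$. By 2.3 we end with a map $\phi$ such that $\mathsf g_{\mathbf o}\phi(g,g')=gg'$. $\square$

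Remark 1. The second limit in (18) shows what the reflections do. They produce the sign of $1+y^v$ in (11), and so they allow the product of two group elements to pass from one orthant to another.

### *6.2 The quantum groups $GL_q(N,\mathbb R)$ and $SL_q(N,\mathbb R)$*

Let $G=GL_N$ or $SL_N$ with $N\ge2$, and put $u=u^{\mathbf o}$. All entries of $u$ are nonzero. Let $U_{ij}$ be the self-adjoint operator and $t_{ij}$ the reflection of the variable $u_{ij}$. We represent $M$ faithfully on the tensor product of the regular representations of $M_{\beta_1},\dots,M_{\beta_\ell}$.

**Theorem 15.** (i) *The operators $U_{ij}$ are affiliated with $M$ and have spectrum $\mathbb R$. Together with the reflections $t_{ij}$ they generate $M$.*

(ii) *There is a dense domain, invariant under all $U_{ij}$, on which they define a $*$-representation of $\mathcal O(GL_q(N,\mathbb R))$, respectively $\mathcal O(SL_q(N,\mathbb R))$.*

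(iii) *The comultiplication is given on the generators by*
$$\Delta(u_{ij})=(u_{i1}\otimes u_{1j})\boxplus\dots\boxplus(u_{iN}\otimes u_{Nj}).$$
*In particular, $\Delta(U_{ij})$ is a self-adjoint extension of $\sum_lU_{il}\otimes U_{lj}$.*

**Proof.** (i): By Proposition 7(ii), $U_{ij}$ is unitarily equivalent in $M$ to $X_w$ for a path $w$ starting at $e_i$. Since $w\notin2\Lambda_{\mathbf o}$, this operator has spectrum $\mathbb R$. The generation statement is Proposition 8.

(ii): Let $\mathcal D_\beta$ be the space of entire vectors of the regular Weyl system over $\Lambda_\beta$. By (12), the operators of the matrix $u^\beta$ satisfy (1) on $\mathcal D_\beta$. This matrix is triangular, and its quantum determinant is the operator of the constant path $e_1+\dots+e_N$. That operator is invertible on $\mathcal D_\beta$, and it equals $1$ for $SL_N$. So we have a $*$-representation on each $\mathcal D_\beta$.

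Let $\mathcal D$ be the algebraic tensor product of $\mathcal D_{\beta_1},\dots,\mathcal D_{\beta_\ell}$. By Lemma 3(ii) and induction on the word, $U_{ij}$ acts on $\mathcal D$ as the $(i,j)$ entry of the ordinary product of these operator matrices. This is the tensor product of the $\ell$ representations.

(iii): By Proposition 7, $\Delta(u)=u^{\mathbf{oo}}=uu$. The last assertion is Lemma 3(ii). $\square$

### *6.3 The real quantum spaces*

Let $\Lambda$ be the lattice with a basis $x=(x_1,\dots,x_N)$ of the type of a row, and put $\mathcal R=M(\Lambda)$. The operators $X_j=X_{x_j}$ satisfy $X_jX_l=qX_lX_j$ for $j<l$, and all $2^N$ combinations of signs occur. We regard $\mathcal R$ as the von Neumann algebra of the real quantum $N$-space. Put $\delta=x_1+\dots+x_N$. The weight $\varphi_{\mathcal R}=\tau(|X_\delta|\,\cdot)$ is the analog of Lebesgue measure.

**Theorem 16.** *For $G=GL_N$ and $SL_N$ there is a unique normal unital $*$-homomorphism $\Delta_{\mathcal R}:\mathcal R\to\mathcal R\otimes M$ such that*
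$$\Delta_{\mathcal R}(x_j)=(x_1\otimes u_{1j})\boxplus\dots\boxplus(x_N\otimes u_{Nj}).$$
*It is injective and satisfies $(\Delta_{\mathcal R}\otimes\mathrm{id})\Delta_{\mathcal R}=(\mathrm{id}\otimes\Delta)\Delta_{\mathcal R}$. For $G=SL_N$ the weight $\varphi_{\mathcal R}$ is invariant.*

**Proof.** For a letter $\beta=e_a-e_b$ put
$$Lx_j=[jj],\qquad d=x_a-x_b,\qquad c=[ab]-[bb],\qquad\epsilon=\epsilon(\beta).$$
By (13), the formula of Lemma 11 defines a normal embedding $\vartheta_\beta:\mathcal R\to\mathcal R\otimes M_\beta$ with $\vartheta_\beta(x)=xu^\beta$. We iterate these embeddings along a word $\mathbf i$. By Lemma 6 the result sends $x$ to $xu^{\mathbf i}$, so it takes values in $\mathcal R\otimes M_{\mathbf i}$. For $\mathbf i=\mathbf o$ we obtain $\Delta_{\mathcal R}$. It is unique because the $x_j$ generate $\mathcal R$. Both sides of the coaction identity send $x$ to $xu^{\mathbf{oo}}$.

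For $SL_N$ we have $L\delta=0$. Since $\langle x_j,\delta\rangle=(N+1-2j)/2$, we get $\langle d,\delta\rangle=b-a=\epsilon$. Moreover $B(d,d)=-1$, and $Ld$ and $c$ are the same paths as in the proof of right invariance in Theorem 13. So (15) holds. Each $\vartheta_\beta$ is therefore $\varphi_{\mathcal R}$-unitary, and so is $\Delta_{\mathcal R}$. $\square$

Remark 2. For $N=2$ the operators $X_1,X_2$ generate the direct sum of the four quantum quarter planes of [S]. On each of them $\varphi_{\mathcal R}$ is given, up to a constant factor, by the covariant functional $h_0$ of [S, Section 5]. Theorem 16 thus provides an action of the locally compact quantum group $GL_q(2,\mathbb R)$ on these four quarter planes with their reflections, and an action of $SL_q(2,\mathbb R)$ which preserves this integral.
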